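\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hh}{\mathbb{H}}

\begin{document}

\title{On Makarov's theorem for minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether harmonic measure on a minimal disk has dimension one, as it does on a simply connected plane domain. We assume a quadratic area bound, which is automatic in the plane. The lower half of Makarov's theorem then holds in every codimension, with an iterated logarithm gauge. The upper half fails, even for embedded solutions of Plateau's problem in $\R^3$. For stable disks in $\R^3$, we show that the dimension is less than $8/7$, and that this is false without stability. The proofs treat curvature as the drift of a dyadic martingale. The examples are built from modular forms.
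\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\R^n$ be a Jordan curve spanned by a minimal disk. Brownian motion on the disk eventually reaches $\Gamma$, and the law of the exit point is called harmonic measure. In 1942, M.~Tsuji \cite{tsuji} extended the F.~and M.~Riesz theorem to this setting: if $\Gamma$ is rectifiable, then harmonic measure and length have the same null sets. For plane curves, the non-rectifiable case was settled by N.~Makarov \cite{makarov85}, who proved that harmonic measure has dimension exactly 1, however large $\Gamma$ may be.

Does Makarov's theorem survive when the curve leaves the plane? The analogous question for open subsets of $\R^n$ has been studied at length, see \cite{JW, bourgain, wolff} and the recent paper \cite{BJ}. Minimal disks with very irregular boundaries have also been constructed, for instance by Mart\'in and Nadirashvili \cite{MN}. However, we have not found the question for minimal surfaces treated in the literature, even for solutions of Plateau's problem. The purpose of this paper is to answer it.

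By a {\em minimal disk}, we mean a non-constant harmonic map $X:\D\to\R^n$ with $|X_x|=|X_y|=:\lambda$ and $X_x\perp X_y$. We use the following terms:
\begin{itemize}
\item If $X$ is bounded, its {\em harmonic measure} $\omega$ is the image of $d\theta/2\pi$ under the radial limits of $X$. We write $\dim\omega$ for the least Hausdorff dimension of a set of full measure.
\item $X$ has {\em bounded density} if, for some $\Theta$ and all balls $B(p,r)\subset\R^n$,
\begin{equation}\label{eq:density}
\int_{X^{-1}(B(p,r))}\lambda^2\,dxdy\le\Theta r^2 .
\end{equation}
\item An immersed minimal disk in $\R^3$ is {\em stable} if
\begin{equation}\label{eq:stable}
2\int \phi^2\,\Delta\log\lambda\;dxdy\le\int|\nabla\phi|^2\,dxdy,\qquad \phi\in C_c^\infty .
\end{equation}
\item A minimal disk bounded by a Jordan curve has {\em least area} if no map of smaller area is continuous on $\overline\D$, smooth in $\D$, and takes $\partial\D$ homeomorphically onto that curve.
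\end{itemize}
A univalent function is a stable minimal disk which satisfies \eqref{eq:density} with $\Theta=\pi$. Thus bounded density is our substitute for univalence.

The lower half of Makarov's theorem needs no other assumption:

\begin{theorem}\label{thm:lower}
Let $X:\D\to\R^n$ be a bounded minimal disk of bounded density. Then $\omega$ is absolutely continuous with respect to the Hausdorff measure with gauge
$$
r\exp\Bigl(C\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r}\Bigr),\qquad C=C(n,\Theta).
$$
In particular, sets of dimension less than $1$ have harmonic measure zero.
\end{theorem}

The upper half takes a different form:

\begin{theorem}\label{thm:upper}
There is an absolute constant $d_0<8/7$ with the following property. If $X:\D\to\R^3$ is a bounded stable minimal immersion of bounded density, then $\omega$ is carried by a set of packing dimension at most $d_0$. If, in addition, the Gauss map omits an open set, then $\dim\omega=1$.
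\end{theorem}

The last statement applies to minimal graphs, and includes the case of plane domains. In general, the dimension really can exceed 1:

\begin{theorem}\label{thm:examples}
For every $1<d\le1.145$, there is an embedded minimal disk in $\R^3$ of bounded density, bounded by a Jordan curve, with $\dim\omega=d$. It is stable if $d\le1.05$, and it has least area if $d\le1.025$.
\end{theorem}

Hence Makarov's theorem is false for solutions of Plateau's problem. Since $8/7<1.145$, we also see that stability cannot be dropped from Theorem \ref{thm:upper}. The supremum of $\dim\omega$ over the disks in Theorem \ref{thm:upper} lies in $[1.05,\,8/7)$. We do not determine its exact value.

The number $8/7$ arises as follows. If the surface has total curvature $-\kappa$ per unit of hyperbolic area, then $\lambda$ grows like $(1-|z|)^{-\kappa}$ along typical radii, which produces dimension $1/(1-\kappa)$. Stability forces $2\kappa$ to be at most $1/4$, the bottom of the spectrum of the hyperbolic plane.

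To recognize our examples as minimizers, we prove in Section \ref{sec:retraction} a pointwise criterion for a minimal disk to have least area, which requires no regularity of the boundary. The closest earlier results are the criteria of Chuaqui, Duren and Osgood \cite{CDO1,CDO2} for injectivity and quasiconformal extension.

\begin{remark}
Without \eqref{eq:density}, both bounds fail for flat immersions. The universal covering map of $\D\setminus K$ charges $K$ whenever $K\subset\D$ is a compact set of positive capacity, and such a set may have dimension 0. In the other direction, Bishop \cite{bishop} found $f\in H^\infty$ whose boundary values are uniformly distributed in $\D$. Precomposing with the universal covering of $\D\setminus\{f'=0\}$, which is an inner function, gives an immersion with $\dim\omega=2$.
\end{remark}

\subsection*{Notation}
Conditions \eqref{eq:density} and \eqref{eq:stable} are conformally invariant, so we usually parametrize by the upper half-plane $\Hh=\{z=x+iy: y>0\}$. Then $\omega$ has the same null sets as the image of $dx$ under the vertical limits of $X$. The {\em area} of $E\subset\Hh$ means $\int_E\lambda^2$. The function $\sigma=\log\lambda$ is subharmonic. For an immersion in $\R^3$ with Gauss map $g$ and Gauss curvature $K$, we put
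\begin{equation}\label{eq:k}
k=y^2\Delta\sigma=-K(y\lambda)^2=4(y\,g^\#)^2,\qquad g^\#=\frac{|g'|}{1+|g|^2}.
\end{equation}
Finally, $L(y)=\log(1/y)$ and $\Psi(y)=\sqrt{L(y)\log\log L(y)}$.

\section{Background on martingales}

We need two almost everywhere statements about averages along vertical lines. For a dyadic interval $I$, let $\square_I=I\times[|I|/2,|I|]$.

\subsection{Drift}
The first statement is a special case of a theorem of Llorente and Nicolau \cite{LN}, which extends Makarov's martingale approach \cite{makarov90} to non-harmonic functions. We recall the short proof.

\begin{lemma}\label{lem:drift}
Suppose that $u\in C^3(\Hh)$ satisfies
\begin{equation}\label{eq:bloch}
y|\nabla u|+y^2|\Delta u|+y^3|\nabla\Delta u|\le A.
\end{equation}
Then, with an absolute constant $C$, for a.e.~$x$,
$$
\limsup_{y\to0}\frac1{\Psi(y)}\Bigl|u(x+iy)-\int_y^1t\,\Delta u(x+it)\,dt\Bigr|\le CA .
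$$
\end{lemma}

\begin{proof}
The function $T=u-yu_y-\int_y^1t\Delta u\,dt$ satisfies $T_y=yu_{xx}$. Therefore, the average of $T(\cdot+iy)$ over a dyadic interval $I$ has $y$-derivative at most $2A/|I|$ in absolute value. It has a limit $M_I$ as $y\to0$, which is within $2A$ of the average at height $|I|$. The numbers $M_I$ form a dyadic martingale.

The $x$-derivative of the integral in $T$ is at most $\int_y^1At^{-2}dt\le A/y$. Together with \eqref{eq:bloch}, this shows that the oscillation of $T$ on $\square_I$ is $O(A)$ when $|I|\le1$. So $T=M_I+O(A)$ on $\square_I$, and the increments of $M$ are $O(A)$. The lemma now follows from the law of the iterated logarithm for martingales with bounded increments \cite{stout}.
\end{proof}

\subsection{Box averages}
The second statement converts a bound on every box to a bound along almost every line. It is a variant of the argument used in \cite[Theorem 2.1]{ivrii} to compare a square function with a sum of local variances.

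\begin{lemma}\label{lem:boxes}
Suppose that $|G|+y|\nabla G|$ is bounded in $\Hh$, and that the average of $G$ over every box $\square_I$ with respect to $dxdy/y$ is at least $\varepsilon$. Then
$$
\liminf_{y\to0}\frac1{L(y)}\int_y^1G(x+it)\,\frac{dt}t\ge\varepsilon\qquad\text{for a.e.~}x.
$$
\end{lemma}

\begin{proof}
Let $G_j(x)=\int_{2^{-j-1}}^{2^{-j}}G(x+it)\,dt/t$, and let $\mathbb E_j$ denote averaging over the dyadic intervals of length $2^{-j}$. By assumption, $\mathbb E_jG_j\ge\varepsilon\log2$. Fix $m\ge1$. Since $|G_j'|\lesssim2^j$, we have $G_j=\mathbb E_{j+m}G_j+O(2^{-m})$. As $j$ runs through a residue class modulo $m$, the functions $\mathbb E_{j+m}G_j-\mathbb E_jG_j$ are bounded martingale differences, so their Ces\`aro means tend to zero a.e. It remains to let $m\to\infty$.
\end{proof}

\section{Distortion estimates}

In this section, we derive substitutes for Koebe's theorems. Implicit constants may depend on $n$ and $\Theta$.

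\subsection{A normal family}
Let $\mathcal F$ be the family of minimal disks $X:\D\to\R^n$ which satisfy \eqref{eq:density}, normalized by $X(0)=0$ and $\max_{|z|\le1/2}|X|=1$. The next proof is the length-area argument from the theory of mean valent functions \cite{hayman}.

\begin{lemma}\label{lem:normal}
The family $\mathcal F$ is uniformly bounded on compact subsets of $\D$. Thus it is normal, and its limits are non-constant.
\end{lemma}

\begin{proof}
Fix $1/2<s<1$ and suppose that $M=\max_{|z|=s}|X|>e$. Let $v=\min(1,\log^+|X|/\log M)$. Then $v$ vanishes for $|z|\le1/2$. As $|X|$ is subharmonic, $v$ takes the value 1 on each circle $|z|=t$ with $s\le t<1$, so the integral of $v^2+|\nabla v|^2$ over each such circle is bounded below. Integrating in $t$ and using Poincar\'e's inequality, we obtain $\int|\nabla v|^2\gtrsim1-s$. On the other hand, $|\nabla|X||\le\lambda$. Applying \eqref{eq:density} with $r=e,e^2,\dots$ gives
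$$
\int|\nabla v|^2\le\frac1{\log^2M}\int_{1<|X|<M}\frac{\lambda^2}{|X|^2}\lesssim\frac1{\log M}.
$$
Hence $\log M\lesssim1/(1-s)$.
\end{proof}

Because of branch points, $\sigma$ need not satisfy \eqref{eq:bloch}. We therefore let $\bar\sigma$ be the hyperbolic convolution of $\sigma$ with a fixed smooth radial probability density of compact support, and set $\ell=ye^{\bar\sigma}$. The function $\bar\sigma$ is subharmonic, since convolution commutes with the hyperbolic Laplacian.

\begin{lemma}\label{lem:koebe}
If $X:\Hh\to\R^n$ satisfies \eqref{eq:density}, then $\bar\sigma$ satisfies \eqref{eq:bloch} with $A=A(n,\Theta)$. Furthermore, for $z=x+iy\in\Hh$:

{\em (i)} $|X(z')-X(z)|\lesssim\ell(z)$ if $z'$ is within hyperbolic distance $1$ of $z$.

{\em (ii)} If $0<\delta\le\ell(z)$, the set $\{z':|z'-z|\le y/4,\ |X(z')-X(z)|\le\delta\}$ has area $\gtrsim\delta^2$.
\end{lemma}

\begin{proof}
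Take a M\"obius map $m:\D\to\Hh$ with $m(0)=z$, and choose $R>0$ so that $\tilde X=(X\circ m-X(z))/R$ lies in $\mathcal F$. Then
\begin{equation}\label{eq:rescale}
\log(y\lambda)\circ m(\zeta)=\log R+\log\tilde\lambda(\zeta)+\log\tfrac{1-|\zeta|^2}2 .
\end{equation}
By Lemma \ref{lem:normal}, the subharmonic functions $\log\tilde\lambda$ are locally bounded above, and no sequence of them tends to $-\infty$. So they are bounded in $L^1_{\rm loc}(\D)$. The convolution of $\log(y\lambda)$ is $\log\ell$ plus a constant. It follows that $\log\ell\circ m-\log R$ and each of its derivatives are uniformly bounded at $\zeta=0$. This proves \eqref{eq:bloch} and shows that $\ell(z)\asymp R$, which gives (i).

For (ii), Lemma \ref{lem:normal} shows that the maximum of $|X-X(z)|$ over $\{|z'-z|\le y/4\}$ is $\gtrsim\ell(z)$. Let $B$ be the largest disk centered at $z$, of radius at most $y/4$, on which $|X-X(z)|\le\delta$. Then $\max_B|X-X(z)|\gtrsim\delta$. After rescaling, the restriction of $X$ to $2B$ belongs to $\mathcal F$. By compactness, the area of $B$ is $\gtrsim\delta^2$.
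\end{proof}

\subsection{Stable disks}
The Gauss maps of stable disks form a normal family. Otherwise, Zalcman's lemma \cite{zalcman} would produce a non-constant meromorphic function $g$ on $\mathbb C$ with $8\int(g^\#)^2\phi^2\le\int|\nabla\phi|^2$ for all test functions. This is impossible, as there are test functions which increase to 1 and whose Dirichlet integrals tend to 0.

\begin{lemma}\label{lem:stable}
If $X:\Hh\to\R^3$ is a stable immersion which satisfies \eqref{eq:density}, then $\sigma$ satisfies \eqref{eq:bloch} and $\ell\asymp y\lambda$.
\end{lemma}

\begin{proof}
Consider a convergent sequence of stable immersions in $\mathcal F$. We may assume that the Gauss maps converge, and near a given point we may rotate $\R^3$ so that they are bounded. In the Weierstrass representation
\begin{equation}\label{eq:weierstrass}
X=\re\int f\cdot\bigl(1-g^2,\ i(1+g^2),\ 2g\bigr)\,dz,\qquad\lambda=|f|(1+|g|^2),
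\end{equation}
the functions $f$ then have no zeros near this point. By Hurwitz's theorem, neither does their limit. So every limit is an immersion. Consequently, the functions $\log\tilde\lambda$ in \eqref{eq:rescale} are locally bounded, together with their derivatives.
\end{proof}

\section{Applications to harmonic measure}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Since $\Delta\bar\sigma\ge0$, Lemma \ref{lem:drift} provides a constant $C_1\ge1$ such that for a.e.~$x$,
\begin{equation}\label{eq:lil}
\ell(x+iy)\ge ye^{-C_1\Psi(y)}
\end{equation}
when $y$ is small. Let $E$ be the set of $x$ for which the vertical limit $X(x)$ exists and \eqref{eq:lil} holds for all $y\le y_0$. As $y_0\to0$, these sets exhaust almost all of $\R$. It suffices to show that for small $r$ and any $p$,
\begin{equation}\label{eq:frostman}
\bigl|\{x\in E:X(x)\in B(p,r)\}\bigr|\lesssim re^{2C_1\Psi(r)} .
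\end{equation}

Let $j_0$ be the largest integer with $2^{-j_0}\ge re^{C_1\Psi(r)}$. Take $x$ in the set above and write $z_j=x+i2^{-j}$. We claim that for some $j\ge j_0$,
\begin{equation}\label{eq:witness}
X(z_j)\in B(p,2r)\qquad\text{and}\qquad\ell(z_j)\ge cr/j^2,
\end{equation}
where $0<c\le1$ depends only on $n$ and $\Theta$. If $X(z_j)\in B(p,2r)$ for all $j\ge j_0$, we take $j=j_0$, since $\ell(z_{j_0})\ge r$ by \eqref{eq:lil}. Otherwise, let $j_1\ge j_0$ be the last index with $X(z_{j_1})\notin B(p,2r)$. By Lemma \ref{lem:koebe}(i), $r\lesssim\sum_{j>j_1}\ell(z_j)$, so some $j>j_1$ works.

Now fix $j$, and consider a $2^{-j}$-separated set of points $x$ which satisfy \eqref{eq:witness}. By Lemma \ref{lem:koebe}(ii), they give disjoint subsets of $X^{-1}(B(p,3r))$, each of area $\gtrsim r^2/j^4$. By \eqref{eq:density}, there are $O(j^4)$ of them. Therefore, the left side of \eqref{eq:frostman} is
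$$
\lesssim\sum_{j\ge j_0}j^42^{-j}\lesssim j_0^42^{-j_0}\lesssim re^{2C_1\Psi(r)}. \qedhere
$$
\end{proof}

\subsection{Average curvature}

\begin{lemma}\label{lem:curvature}
There is an absolute constant $\kappa_0<1/8$ such that for every stable minimal immersion $X:\Hh\to\R^3$ and a.e.~$x$,
$$
\limsup_{y\to0}\frac1{L(y)}\int_y^1k(x+it)\,\frac{dt}t\le\kappa_0 .
$$
\end{lemma}

\begin{proof}
By a theorem of Fischer-Colbrie and Schoen \cite[Theorem 1]{FS}, stability is equivalent to the existence of a positive solution of $\Delta\xi+2(\Delta\sigma)\xi=0$. Put $w=\log\xi$, so that
\begin{equation}\label{eq:w}
y^2\Delta w=-2k-y^2|\nabla w|^2 .
\end{equation}
By the normality of the Gauss maps, Harnack's inequality and interior estimates, the pairs $(g,w)$ with $w(i)=0$ form a precompact family in $C^\infty_{\rm loc}(\Hh)$. Up to adding constants to $w$, this family is invariant under the affine automorphisms of $\Hh$. Hence $y^j|\nabla^jw|$ is bounded for each $j\ge1$.

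From Lemma \ref{lem:drift} and \eqref{eq:w}, for a.e.~$x$,
$$
w(x+iy)=-\int_y^1\bigl(2k+t^2|\nabla w|^2\bigr)\frac{dt}t+o(L(y)).
$$
We also have $w(x+iy)=w(x+i)-\int_y^1w_y\,dt$. Comparing the two expressions and completing the square, we get
\begin{equation}\label{eq:identity}
\int_y^12k\,\frac{dt}t=\int_y^1\Bigl(\frac14-G\Bigr)\frac{dt}t+o(L(y)),\qquad G=\bigl|y\nabla w-(0,\tfrac12)\bigr|^2 .
\end{equation}
This already proves the estimate with $1/8$ in place of $\kappa_0$.

To gain a definite amount, we show that the average of $G$ over any box is at least an absolute constant $\varepsilon>0$. If not, by affine invariance and compactness, some limit pair has $G\equiv0$ on $\square_{[0,1]}$. Then $w=\frac12\log y+{\rm const}$ there, and \eqref{eq:w} gives $k\equiv1/8$, that is, $(g^\#)^2=1/(32y^2)$. But $\log g^\#$ is superharmonic where $g^\#>0$, while $\log(1/y)$ is strictly subharmonic. This contradiction proves the claim. By Lemma \ref{lem:boxes} and \eqref{eq:identity}, we may take $\kappa_0=1/8-\varepsilon/2$.
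\end{proof}

The last step is in the spirit of Hedenmalm's work \cite{hedenmalm}, where a strict inequality also comes from the fact that the modulus of a holomorphic function cannot imitate the hyperbolic density.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Lemmas \ref{lem:stable} and \ref{lem:drift}, for a.e.~$x$,
\begin{equation}\label{eq:growth}
\sigma(x+iy)=\int_y^1k(x+it)\,\frac{dt}t+o(L(y)).
\end{equation}
Fix $0<a<1-\kappa_0$. By Lemma \ref{lem:curvature}, almost all of $\R$ is covered by countably many bounded sets $E$, on each of which $\ell(x+iy)\le y^a$ for all $y\le y_0(E)$. Let $x,x'\in E$ with $y=|x-x'|\le y_0(E)$. Join them by two vertical segments and a horizontal one at height $y$. By Lemma \ref{lem:koebe}(i), $|X(x)-X(x')|\lesssim y^a$. Thus $X(E)$ has upper box dimension at most $1/a$. Letting $a\to1-\kappa_0$ proves the first statement, with $d_0=1/(1-\kappa_0)$.

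If the Gauss map omits an open set, we may assume that $g$ is bounded. Then $\log(1+|g|^2)$ is a bounded function which satisfies \eqref{eq:bloch} and has Laplacian $k/y^2$. By Lemma \ref{lem:drift}, the integral in \eqref{eq:growth} is $o(L(y))$ for a.e.~$x$. The argument above now works for every $a<1$, and Theorem \ref{thm:lower} gives the opposite inequality.
\end{proof}

\section{The Retraction Lemma}\label{sec:retraction}

Throughout this section, $X:\Hh\to\R^3$ is a minimal immersion with
\begin{equation}\label{eq:bk}
y|\nabla\sigma|\le b,\qquad k\le k_0 .
\end{equation}
If $k_0\le1/8$, then $X$ is stable, by Hardy's inequality $\int\phi^2/y^2\le4\int|\nabla\phi|^2$. We now give conditions for embeddedness and for least area.

\subsection{Embeddedness}
The following lemma is a first order counterpart of the criterion in \cite{CDO1}. As in that paper, the proof uses a differential inequality along hyperbolic geodesics.

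\begin{lemma}\label{lem:embedded}
Suppose that $k_0+2b+b^2<1$. Then $X$ extends to a proper embedding of $\overline\Hh=\Hh\cup\R$, it has bounded density, and for distinct $z=x+iy$ and $z'$ in $\overline\Hh$,
\begin{equation}\label{eq:twopoint}
|X(z)-X(z')|\asymp|z-z'|\,\lambda(z^*),\qquad z^*=x+i\bigl(y+|z-z'|\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Note that $b<1/2$. By \eqref{eq:bk}, $\lambda\lesssim y^{-b}$ on bounded sets, so $X$ extends to a locally $(1-b)$-H\"older map of $\overline\Hh$.

Suppose that $X(z_1)=X(z_2)=p$ for distinct $z_1,z_2\in\overline\Hh$. Parametrize the hyperbolic geodesic between them by arc length $t$, and let $U=|X-p|$. Since $b<1/2$, the function $U/\sqrt y$ tends to zero at both ends. So it has a positive interior maximum.

Let $\psi$ and $\nu$ be the hyperbolic derivatives of $\log y$ along and across the geodesic, and let $\sigma_t$ and $\sigma_n$ be those of $\sigma$. Then
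$$
\psi^2+\nu^2=1,\qquad\psi_t=-\nu^2,\qquad\sigma_t^2+\sigma_n^2\le b^2 .
$$
The image curve has speed $v=y\lambda$. Its geodesic curvature is $|\nu+\sigma_n|/v$, and its normal curvature is at most $\sqrt{|K|}=\sqrt k/v$. Hence its unit tangent $T$ satisfies $|T_t|^2\le(\nu+\sigma_n)^2+k_0$. If $\beta$ is the angle between $T$ and $X-p$, then $U_t=v\cos\beta$ and
$$
U_{tt}\ge\frac{v_t}vU_t+\frac{v^2\sin^2\beta}U-v|T_t|\sin\beta\ge(\psi+\sigma_t)U_t-\frac{|T_t|^2}4U .
$$
At the maximum, $U_t/U=\psi/2$ and $U_{tt}/U\le\psi^2/4-\nu^2/2$. Substituting, we arrive at
$$
1\le2(\nu\sigma_n-\psi\sigma_t)+\sigma_n^2+k_0\le2b+b^2+k_0,
$$
a contradiction. Thus $X$ is injective on $\overline\Hh$.

To prove \eqref{eq:twopoint}, we normalize so that $z^*=i$, $X(i)=0$ and $\lambda(i)=1$. The normalized maps which satisfy \eqref{eq:bk} form a compact family under locally uniform convergence on $\overline\Hh$, and all of them are injective. The pairs $(z,z')$ range over a bounded set, and approach the diagonal only at $(i,i)$, where the difference quotient tends to 1. So \eqref{eq:twopoint} follows by compactness. Taking $z=i$ shows that
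\begin{equation}\label{eq:infinity}
|X(z')|\gtrsim|z'|^{1-b}\qquad\text{as }z'\to\infty,
\end{equation}
so $X$ is proper.

Finally, suppose that $X(z)\in B(p,r)$. Let $z'$ be a point farthest from $z$ with $|X(z')-X(z)|\le2r$, and let $s=|z-z'|$. Then $X^{-1}(B(p,r))$ lies in the disk of radius $s$ about $z$. If $s\le y/2$, then $\lambda\asymp\lambda(z^*)$ on this disk. Otherwise, $\lambda\lesssim\lambda(z^*)(s/t)^b$ at its points of height $t$. In both cases, the area of its part in $\Hh$ is $\lesssim s^2\lambda(z^*)^2$, which is $\lesssim r^2$ by \eqref{eq:twopoint}.
\end{proof}

\subsection{Least area}
In \cite{CDO2}, the critical points of $|X-p|^2/(y\lambda)$ are used to fiber space by circles. We replace the weight $y\lambda$ by $\sqrt y$. With this choice, the projection onto the surface does not increase area.

\begin{lemma}[Retraction Lemma]\label{lem:retraction}
Suppose that
\begin{equation}\label{eq:criterion}
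8k_0+\tfrac13(1+4b)^2\le1 .
\end{equation}
Let $\Gamma=X(\R)$. There is a continuous map $\pi:\R^3\to\overline\Hh$ with $\pi\circ X={\rm id}$, such that on $\R^3\setminus\Gamma$, the map $X\circ\pi$ is smooth and does not increase two-dimensional area. Consequently, $X(\Omega)$ has least area for every bounded Jordan domain $\Omega\subset\Hh$.
\end{lemma}

\begin{proof}
Condition \eqref{eq:criterion} gives $k_0\le1/12$ and $b<1/5$, so Lemma \ref{lem:embedded} applies. For $p\notin\Gamma$, the function
$$
F_p(z)=|X(z)-p|^2/\sqrt y
$$
is proper on $\Hh$, by \eqref{eq:infinity}. We compute its derivatives in the metric of the surface, using the frame $e_1=X_x/\lambda$, $e_2=X_y/\lambda$ and the unit normal $N$. Write $v=y\lambda$ and $V=(X-p)/v$. The gradient of $F_p$ equals $2Z/\sqrt y$, where
$$
Z=(X-p)^\top-\tfrac14|X-p|^2\,\nabla\log y,\qquad\nabla\log y=e_2/v .
$$
At a critical point, define $u$ by $|V|^2=16u$. Then
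$$
V^\top=4u\,e_2,\qquad\langle V,N\rangle^2=16u(1-u),\qquad0\le u\le1 .
$$

The formula for the Hessian in a conformal metric gives
$$
\Hess\log y=-v^{-2}(e_2\otimes e_2+E),\qquad E=s\otimes e_2+e_2\otimes s-\langle s,e_2\rangle I,
$$
where $s=y\sigma_xe_1+y\sigma_ye_2$. The matrix $E$ is symmetric and trace-free, with norm $|s|\le b$. If $S$ is the second fundamental form, then $vS$ is trace-free with norm $\sqrt k$. At a critical point, the covariant derivative of $Z$ is therefore
$$
M=I+\langle V,N\rangle\,vS-2u\,e_2\otimes e_2+4u(e_2\otimes e_2+E)=(1+u)I+M_0,
$$
where $M_0$ is symmetric and trace-free, and
$$
\|M_0\|\le u(1+4b)+4\sqrt{k_0\,u(1-u)} .
$$
By the Cauchy--Schwarz inequality and \eqref{eq:criterion},
$$
\|M_0\|^2\le\Bigl(\tfrac13(1+4b)^2+8k_0\Bigr)\bigl(3u^2+2u(1-u)\bigr)\le u^2+2u .
$$
Hence $\det M=(1+u)^2-\|M_0\|^2\ge1$, and $M$ is positive definite.

We have shown that every critical point of $F_p$ is a non-degenerate minimum. Their basins under the descending gradient flow are disjoint open sets which cover $\Hh$. So there is exactly one critical point $\pi(p)$. It depends smoothly on $p$, and $\pi(X(z))=z$. Differentiating the equation $Z=0$ with respect to $p$ in a direction $q\in\R^3$ yields
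$$
M\cdot d(X\circ\pi)(q)=\langle q,e_1\rangle\,e_1+\langle q,e_2-V/2\rangle\,e_2 .
$$
The vectors $e_1$ and $e_2-V/2$ are orthonormal, since $|e_2-V/2|^2=1-4u+4u$. Thus $X\circ\pi$ multiplies areas by at most $1/\det M\le1$.

On $\Gamma$, set $\pi=X^{-1}$. To check continuity, let $p\to X(x)$ with $p\notin\Gamma$. Testing at $x+i\varepsilon$ shows that $\limsup\min F_p\lesssim\varepsilon^{3/2-2b}$ for every $\varepsilon>0$, so $\min F_p\to0$. By \eqref{eq:infinity}, $\pi(p)$ stays bounded. Hence $X(\pi(p))\to X(x)$, and $\pi(p)\to x$.

Now let $f:\overline\D\to\R^3$ be a competitor which spans $X(\partial\Omega)$. Then $\pi\circ f$ takes $\partial\D$ homeomorphically onto $\partial\Omega$, so it covers $\Omega$. The preimage of $\Omega$ lies in $\D\setminus f^{-1}(\Gamma)$. By the area formula, the area of $X(\Omega)$ is at most that of $f$.
\end{proof}

\section{A modular example}

In this section, we prove Theorem \ref{thm:examples}. Put
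$$
\kappa=1-1/d\in(0,\,0.127],\qquad\theta=(1+\kappa)/6,\qquad q=e^{2\pi iz}.
$$
We use the Eisenstein series $E_2,E_4$ and Dedekind's function $\eta=q^{1/24}P$, where $P=\prod_{j\ge1}(1-q^j)$.

\subsection{Weierstrass data}
The hyperbolic triangle $\{0<x<1/2,\ |z|>1\}$ has angles $\pi/2,\pi/3,0$ at $i,e^{i\pi/3},\infty$. Since $\theta>1/6$, there is a spherical triangle with angles $\pi/2,\pi/3,\pi\theta$. Place its last vertex at $0$, and let $g$ map the first triangle conformally onto the second, respecting the vertices. By reflection, $g$ extends to a locally injective meromorphic function on $\Hh$, on which the modular group acts by rotations of the sphere. At the cusp, $g=\alpha q^\theta(1+O(q))$ with $\alpha\ne0$. The Schwarzian derivative of $g$ is a holomorphic modular form of weight 4, and so it equals $2\pi^2\theta^2E_4$; see \cite{SS} for a study of this equation.

Define $X$ by \eqref{eq:weierstrass}, with
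$$
f=2\pi i\theta\alpha\;\eta^{24\theta}/g' .
$$
The only zeros of $f$ are double zeros at the poles of $g$, so $X$ is an immersion. Its conformal factor $\lambda$ is a constant multiple of $|\eta|^{24\theta}/g^\#$. As $yg^\#$ and $y^{1/2}|\eta|^2$ are invariant under the modular group, so are the functions
$$
k\qquad\text{and}\qquad\varphi=\sigma+\kappa\log y .
$$

\begin{lemma}\label{lem:numerics}
The immersion $X$ satisfies \eqref{eq:bk} with $b=2.16\kappa$ and $k_0=2.7\kappa$. If $\kappa\le0.1$, one may take $k_0=2.56\kappa$.
\end{lemma}

\begin{proof}
By invariance, it is enough to estimate $k$ and $y|\nabla\varphi|$ for $y\ge\sqrt3/2$. In this region, $|q|<0.00434$ and $y|q|<0.00376$. Note also that $12\theta\le2.254$.

{\em Step 1: the function $f$.} Let $D=q\,d/dq$. The function $u=(g')^{-1/2}$ solves $D^2u=\frac14\theta^2E_4u$. Write $f=s^2$ with $s=1+\sum_{m\ge1}c_mq^m$, so that $s$ is a multiple of $\eta^{12\theta}u$. From $D\eta=E_2\eta/24$ and $12DE_2=E_2^2-E_4$, we obtain the Kaneko--Zagier equation \cite{KZ}
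$$
D^2s-\theta E_2\,Ds+\tfrac12\kappa\theta\,(DE_2)\,s=0 .
$$
Recall that $E_2=1-24\sum a_jq^j$, where $a_j$ is the sum of the divisors of $j$. Therefore, with $c_0=1$,
$$
m(m-\theta)\,c_m=12\theta\sum_{j=1}^ma_j\bigl(\kappa j-2(m-j)\bigr)c_{m-j}.
$$
We claim that $|c_m|\le3\kappa\cdot10^{m-1}$ for $m\ge1$. This holds for $c_1=12\theta\kappa/(1-\theta)$. For $m\ge2$, by induction, the $j$-th term of the sum is at most $\kappa m\,a_j10^{m-j}$ in absolute value. Since $\sum a_j10^{-j}<0.14$, we get $(m-\theta)|c_m|\le3.2\kappa\cdot10^{m-1}$, and the claim follows. Summing the series gives $|s-1|\le0.0018$ and $|Ds|\le3.28\kappa|q|$. Hence
\begin{equation}\label{eq:f}
y\,\bigl|\nabla\log|f|\bigr|=4\pi y\,|Ds/s|\le0.16\kappa .
\end{equation}

{\em Step 2: the function $g$.} We have $g'=2\pi i\theta\alpha\,q^\theta h$, where $h=P^{24\theta}/s^2$. As $|\log P|\le0.00438$, it follows that $|h-1|\le0.024$. Integrating from $i\infty$ along a vertical ray, we find that $g=\alpha q^\theta h_1$, where $h_1$ is an average of $h$ along the ray. In particular, $|h_1-1|\le0.024$. On the line $x=1/2$, we have $q<0$, so $P\ge1$ and $s$ is real. Thus $h_1\ge0.996$ on this line.

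The hypotenuse $R$ of the spherical triangle satisfies $\cos R=\cot\frac\pi3\,\cot\pi\theta$, so
$$
|g(e^{i\pi/3})|^2=\tan^2\frac R2=\frac{\sin(\pi\kappa/6)}{\sin(\pi/3+\pi\kappa/6)}\le0.6046\,\kappa .
$$
Put $t=2\pi\theta y$. Then $t\ge t_0=\pi\sqrt3\,\theta$, where $0.9<t_0<1.0221$, and $t_0<1$ if $\kappa\le0.1$. Since $0.6046\cdot(1.024/0.996)^2<0.64$,
\begin{equation}\label{eq:g}
|g|^2\le0.64\,\kappa\,e^{2(t_0-t)},\qquad y^2|g'|^2\le0.64\,\kappa\,t^2e^{2(t_0-t)} .
\end{equation}
As $t^2e^{-2t}\le e^{-2}$, \eqref{eq:k} gives $k\le2.56\,\kappa\,e^{2t_0-2}$. This proves both bounds for $k$.

{\em Step 3: the gradient.} A direct computation shows that
$$
2y\,\partial_z\bigl(\kappa\log y+\log(1+|g|^2)\bigr)=-i\Bigl(\kappa-\mu\,\frac h{h_1}\Bigr),\qquad\mu=\frac{2t|g|^2}{1+|g|^2}.
$$
By \eqref{eq:g}, $0\le\mu\le1.28\,\kappa t_0\le1.31\kappa$. Since $|h/h_1-1|\le0.05$, the expression above has modulus at most $|\kappa-\mu|+0.05\mu\le\kappa$. Combining this with \eqref{eq:f}, we get $y|\nabla\varphi|\le1.16\kappa$. Hence $y|\nabla\sigma|\le2.16\kappa$ throughout $\Hh$.
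\end{proof}

\subsection{Computing the dimension}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
We insert the constants of Lemma \ref{lem:numerics} into the criteria of Section \ref{sec:retraction}:
\begin{itemize}
\item For $\kappa\le0.127$, we have $k_0+2b+b^2<0.97$. So $X$ is an embedding of bounded density.
\item For $d\le1.05$, that is $\kappa\le1/21$, we have $k_0<0.122$. So $X$ is stable.
\item For $d\le1.025$, that is $\kappa\le1/41$, we have $8k_0+\frac13(1+4b)^2<0.99$. So the Retraction Lemma applies.
\end{itemize}

Let $Y(z)\ge\sqrt3/2$ be the height of the point equivalent to $z$ in the standard fundamental domain. On that domain, $\lambda\asymp1$. By the invariance of $\varphi$, we get $\lambda\asymp(Y/y)^\kappa$ on all of $\Hh$. When $y$ is small, $Y=y/|mz+l|^2$ for some integers $m\ne0$ and $l$, so
$$
Y\le\frac1{m^2y}\qquad\text{and}\qquad Y\le\frac1{2|m|\,|mx+l|}.
$$
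The first inequality shows that $|m|\lesssim y^{-1/2}$. By the Borel--Cantelli lemma, almost every $x$ satisfies $|mx+l|\gtrsim|m|^{-1-\varepsilon}$ for each $\varepsilon>0$. For such $x$, the second inequality gives $Y(x+iy)=y^{o(1)}$. Then \eqref{eq:twopoint} yields
$$
|X(x')-X(x)|=|x'-x|^{1-\kappa+o(1)}\qquad\text{as }x'\to x,\quad x'\in\R .
$$
Since $X$ is a proper embedding, the image of $dx$ has local dimension $1/(1-\kappa)=d$ almost everywhere.

To obtain a bounded surface, restrict $X$ to the half-disk $\Omega=\Hh\cap\D$ and precompose with a Riemann map. The harmonic measure of $\Omega$ has the same null sets as length on $\partial\Omega$. The diameter therefore contributes a measure of dimension $d$. The open semicircle, on which $X$ is smooth, contributes a measure of dimension 1. Hence $\dim\omega=d$.
\end{proof}

\end{document}
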